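\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\qq}{\mathfrak q}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfk}{\mathsf k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\PP}{\mathbf P}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\Id}{\mathbb I}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\arccosh}{arccosh}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
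\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title{Asymptotic expansion and the conical structure of spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that positive asymptotic volume expansion forces a spacetime to become conical at late times. Let $(M,g)$ be an $(n+1)$-dimensional spacetime with a compact Cauchy hypersurface $V$, satisfying the strong energy condition. Suppose that the region within proper time $T$ to the future of $V$ has volume of order $T^{n+1}$. Then, as $T\to\infty$, all but a vanishing fraction of the events in this region have a future which is close to the future of a point in the Minkowski cone over an $\RCD(-(n-1),n)$ space. Closeness is meant in the measured Lorentzian Gromov--Hausdorff sense, after rescaling and after removing a set of small relative volume. We assume no bound on the full curvature tensor, no local non-collapsing, no constant mean curvature foliation and no geodesic completeness.

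The result follows from a Lorentzian counterpart of the Cheeger--Colding theorem that almost volume cones are almost metric cones. Examples show that the limiting cross-sections can be singular, collapsed and non-unique.
\end{abstract}

\tableofcontents

\section{Introduction}

A cosmological singularity theorem deduces geodesic incompleteness from an energy condition and from the expansion of the universe. In Hawking's theorem \cite{Haw} the expansion is measured on a Cauchy hypersurface. Cavalletti and Mondino \cite{CM26} recently showed that it can be measured at future infinity instead: a uniform lower bound on the asymptotic volume expansion bounds the age of the universe, and only Lorentzian cones attain the bound. It is natural to ask what asymptotic expansion says about the region where it is measured, that is, about the geometry at late times.

In Riemannian geometry the corresponding question is answered by Cheeger and Colding \cite{CC}: with non-negative Ricci curvature, maximal volume growth forces every blow-down to be a metric cone. In general relativity, Fischer and Moncrief \cite{FM} suggested that an expanding vacuum spacetime should be modelled at late times on a Lorentzian cone, over most of its volume. Convergence to cones has been proved for constant mean curvature (CMC) Einstein flows under a priori bounds on the full curvature tensor \cite{An,Re,Lo}. In this paper we obtain the conical structure from the strong energy condition and volume growth alone.

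\smallskip
Throughout, $n\ge2$, $N:=n+1$, and $(M,g)$ is a smooth, connected, globally hyperbolic spacetime of dimension $N$ and signature $(-,+,\dots,+)$, with time separation $\tau$. We assume that
\begin{equation}\label{eq:SEC}
\Ric_g(v,v)\ge0\qquad\text{for all timelike }v,
\end{equation}
and that $V\subset M$ is a smooth, compact, spacelike Cauchy hypersurface. We write $t=\tau_V$ for the signed time separation from $V$, and $S_T:=\{0<t<T\}$. For $\alpha\in V$, let $t_\alpha\in(0,\infty]$ be the cut time of the future normal geodesic from $\alpha$. Let $h_\alpha$ be the Jacobian of the normal exponential map along it, so that $h_\alpha(0)=1$. The invariants of \cite{CM26} are
\[
\theta_\alpha:=\lim_{s\to\infty}\frac{h_\alpha(s)}{Ns^n},
\]
and we set $\theta_\alpha:=0$ if $t_\alpha<\infty$. The \emph{total asymptotic expansion} is
\[
\Theta:=\int_V\theta_\alpha\,d\alpha=\lim_{T\to\infty}\frac{\vol_g(S_T)}{T^N}.
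\]

The models are the Minkowski cones. For $r,r'>0$ and $d\in[0,\infty]$ put
\[
\tau_d(r,r'):=\sqrt{r^2+r'^2-2rr'\cosh d}\quad\text{if }r'>re^d,
\qquad \tau_d(r,r'):=0\quad\text{otherwise}.
\]
The cone over a metric measure space $(Z,\sfd,\mm_Z)$ is $C(Z):=(0,\infty)\times Z$, with
\[
\tau_C\big((r,z),(r',z')\big):=\tau_{\sfd(z,z')}(r,r'),\qquad \mm_C:=r^n\,dr\otimes\mm_Z,
\]
and with the auxiliary distance $|r-r'|+\sfd(z,z')$. For smooth $Z$ this is the spacetime $-dr^2+r^2g_Z$.

\subsubsection*{The main results}

\begin{definition}\label{def:conical}
Let $\ve\in(0,1)$, $x_0\in I^+(V)$, $t_0:=t(x_0)$ and $F:=I^+(x_0)\cap S_{t_0/\ve}$. The event $x_0$ is \emph{$\ve$-conical} if there are a pointed $\RCD(-(n-1),n)$ space $(Z,\sfd,\mm_Z,z_0)$, possibly a single point, a Borel set $G\subset F$ and a Borel map
\[
\Psi:G\to F_Z:=\{x\in C(Z):\ \tau_C((1,z_0),x)>0,\ r(x)<1/\ve\}
\]
with the following properties:
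\begin{enumerate}
\item[(i)] $\vol_g(G)>(1-\ve)\vol_g(F)$;
\item[(ii)] $\sup_{x,y\in G}|t_0^{-1}\tau(x,y)-\tau_C(\Psi x,\Psi y)|<\ve$ and $\sup_G|t_0^{-1}t-r\circ\Psi|<\ve$;
\item[(iii)] the Hausdorff distance between $\Psi(G)$ and $F_Z$ is less than $\ve$, and so is the Prokhorov distance between $\Psi_\sharp(\vol_g\llcorner_G)$ and $\mm_C\llcorner_{F_Z}$, both normalized to have mass one.
\end{enumerate}
\end{definition}

Condition (ii) concerns \emph{all} pairs in $G$, so $G$ and $\Psi(G)$ are close in the Lorentzian Gromov--Hausdorff sense of \cite{MiSu}. Since all inequalities are strict, the $\ve$-conical events form an open set.

\begin{theorem}[Asymptotic cones]\label{thm:main}
If $\Theta>0$, then for every $\ve\in(0,1)$
\[
\lim_{T\to\infty}\frac{\vol_g(\{x\in S_T:\ x\text{ is $\ve$-conical}\})}{\vol_g(S_T)}=1.
\]
\end{theorem}

The hypothesis only asks that $\theta_\alpha>0$ on some subset of $V$ of positive area. The rest of the universe may recollapse, and the exceptional sets leave room for black holes in the expanding part.

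Theorem \ref{thm:main} follows from a quantitative statement. Consider the area of the level sets of $t$ and its maximal variant,
\[
A(s):=\int_{\{t_\alpha>s\}}h_\alpha(s)\,d\alpha,\qquad
A^*(s):=\int_V\ \sup_{0\le s'<\min(s,t_\alpha)}h_\alpha(s')\,d\alpha .
\]
One has $A\le A^*$, and both $A(s)/s^n$ and $A^*(s)/s^n$ are non-increasing.

\begin{theorem}[Almost volume cones are almost metric cones]\label{thm:quant}
For every $n\ge2$ and $\ve\in(0,1)$ there is $\delta=\delta(n,\ve)\in(0,1)$ with the following property. If $(M,g,V)$ is as above and, for some $T>0$,
\begin{equation}\label{eq:pinch}
\frac{A(T/\delta)}{(T/\delta)^n}\ \ge\ (1-\delta)\,\frac{A^*(\delta T)}{(\delta T)^n},
\end{equation}
then the $\ve$-conical events fill at least a fraction $1-\ve$ of the volume of $S_T$.
\end{theorem}

The constant $\delta$ does not depend on the spacetime. In particular, the proof has to produce a limit space with no a priori compactness.

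The proof has three parts. In Section \ref{S:foliation} we replace $t$ by a smooth time function whose level sets have almost constant mean curvature. It plays the role of the harmonic approximations in \cite{CC}. In Section \ref{S:limit} we prove a law of cosines in the future of a typical event and construct $Z$. Two difficulties here have no Riemannian analogue: no doubling property is available, and unit timelike vectors can be arbitrarily boosted. They are overcome in Lemmas \ref{lem:local} and \ref{lem:boost}. In Section \ref{S:RCD} we show that $Z$ is an $\RCD(-(n-1),n)$ space.

\subsubsection*{Sharpness and scope}

Proposition \ref{prop:examples} shows that every path of metrics with $\Ric\ge-(n-1)$ and fixed volume form on a closed $n$-manifold is traced at late times by a single spacetime with $\Theta>0$. So the constants $-(n-1)$ and $n$ are optimal, the cone may depend on the scale, and the limiting cross-sections may be singular, non-compact or of lower dimension.

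Theorem \ref{thm:main} applies to every expanding vacuum CMC flow whose Fischer--Moncrief normalized volume has a positive limit (Corollary \ref{cor:CMC}). For such flows it establishes the conical part of their picture with no curvature assumption. They also predict that in vacuum the cross-section is an Einstein manifold. We do not prove this.

\subsubsection*{Related literature}

Area comparison for $\tau_V$ is due to Treude and Grant \cite{TG}, and its equality cases are treated in \cite{Gr,CM26}. Volume and area theorems for future complete cosmological spacetimes appear in \cite{Mi}. The monotone quantities of the Einstein flow were found by Fischer--Moncrief \cite{FM} and Anderson \cite{An}. Without curvature bounds, Lott \cite{Lo} proved that a CMC Einstein flow becomes scale invariant in an integral sense. Proposition \ref{prop:foliation} is a statement of that type, and the remaining sections turn it into a statement on time separations.

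A quantitative splitting theorem under timelike \emph{sectional} curvature bounds was recently obtained by Gigli, Graf, McCann, Ohanyan, Woolgar and Zanardini \cite{G+}. They also show, using Schwarzschild metrics of small mass, that its direct analogue under Ricci bounds is false. This is one reason for allowing an exceptional set in Definition \ref{def:conical}. Convergence and precompactness for classes of generalized cones are studied in \cite{Ke,CGS}.

Calisti, Ketterer and S\"amann \cite{CKS} proved that a timelike curvature-dimension condition on a cone passes to its fibre, under non-branching assumptions. These assumptions are not known in advance for our limits. We therefore first prove a non-sharp $\RCD$ condition by a different argument, and then use their two-dimensional localization to reach the sharp constants.

\section{Preliminaries}

For a spacelike hypersurface, $\nu$ is the future unit normal, $K=\nabla\nu$ is the shape operator and $H=\operatorname{tr}K$.

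\subsection{Volume comparison}

We recall some standard consequences of \eqref{eq:SEC}; see \cite{TG}. The function $t$ is locally Lipschitz on $I^+(V)$, the cut locus is negligible, and $\vol_g(S_T)=\int_0^TA$. Each $h_\alpha^{1/n}$ is concave on $[0,t_\alpha)$, hence $h_\alpha(\lambda s)\ge\lambda^nh_\alpha(s)$ for $\lambda\in(0,1)$. This gives the monotonicity stated in the introduction. By dominated convergence,
\begin{equation}\label{eq:limits}
\lim_{s\to\infty}A(s)/s^n=\lim_{s\to\infty}A^*(s)/s^n=N\Theta.
\end{equation}
The area bound in the next lemma is a flux argument, as in \cite{CMiso}.

\begin{lemma}\label{lem:area}
Let $\Sigma$ be a smooth spacelike Cauchy hypersurface with $H\ge n/s>0$ on $\Sigma\cap I^+(V)$. Then $t\le s$ on $\Sigma$. If $\Sigma\setminus J^+(V)$ lies in a normal collar of $V$ on which $h_\alpha\le1+\eta$, with $\eta\geq 0$, then the area of $\Sigma$ is at most $(1+\eta)A^*(s)$.
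\end{lemma}

\begin{proof}
If $\ell:=\max_\Sigma t>0$, the second variation along a longest geodesic from $V$ to $\Sigma$ gives $H\le n/\ell$ at its endpoint. So $\ell\le s$.

The inextendible normal geodesic $\gamma_\alpha$ meets $\Sigma$ at a single parameter $s(\alpha)$. The map $\alpha\mapsto\gamma_\alpha(s(\alpha))$ is smooth, with Jacobian $|h_\alpha(s(\alpha))|/|g(\nu,\dot\gamma_\alpha)|\le|h_\alpha(s(\alpha))|$. Every point of $\Sigma$ is reached either with $0\le s(\alpha)\le\min(s,t_\alpha)$ or inside the collar. The area formula concludes.
\end{proof}

Fix $x\in M$ and let $f:=\tau(x,\cdot)$. Almost every $y\in I^+(x)$ is joined to $x$ by a unique maximizing geodesic $\gamma_{xy}:[0,1]\to M$, whose unit tangent at $y$ is $Y:=-\nabla f$. In polar coordinates at $x$ the volume density $h(s)$ is such that $h(s)/s^n$ is non-increasing up to the cut time. Let $\mm$ be a constant multiple of $\vol_g$. For Borel $\phi\ge0$ and $\lambda\in(0,1)$ it follows that
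\begin{equation}\label{eq:MCP}
\begin{split}
\int_{I^+(x)}\phi(\gamma_{xy}(\lambda))\,\mm(dy)&\le\lambda^{-N}\int_{I^+(x)}\phi\,d\mm,\\
\int_{I^-(y)}\phi(\gamma_{xy}(\lambda))\,\mm(dx)&\le(1-\lambda)^{-N}\int_{I^-(y)}\phi\,d\mm.
\end{split}
\end{equation}
Let $U$ be a causally convex Borel set. Using the first inequality for $\lambda\ge\frac12$ and the second for $\lambda\le\frac12$, we get the analogue of the segment inequality of \cite{CC}:
\begin{equation}\label{eq:segment}
\iint_{\{x,y\in U,\ x\ll y\}}\int_0^1\phi(\gamma_{xy}(\lambda))\,d\lambda\,\mm(dx)\,\mm(dy)\le2^N\mm(U)\int_U\phi\,d\mm.
\end{equation}
If $x\in U$, every timelike geodesic from $x$ meets $U$ in an initial segment. Integrating by parts along these segments and using $(sh)'\le Nh$, we find
\begin{equation}\label{eq:box}
\int_{U\cap I^+(x)}(f\,Y\zeta+N\zeta)\,d\mm\ge0
\end{equation}
for every Lipschitz $\zeta\ge0$ with compact support in $I^+(x)$.

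\subsection{Optimal transport with logarithmic cost}

For a probability measure $\mu$ on a space with reference measure $\mm$, set $\cU(\mu):=\exp(-\Ent(\mu|\mm)/N)$, where $\Ent(\rho\,\mm|\mm)=\int\rho\log\rho\,d\mm$. If the entropy is $+\infty$, then $\cU(\mu)=0$. Relative entropy does not increase when both measures are pushed forward. For finite measures it is jointly lower semicontinuous under weak convergence.

\begin{definition}
A space $(X,\tau,\mm)$ has \emph{property} (T) if the following holds. Let $\lambda\in(0,1)$, and let $\pi$ be a probability measure with compact support in $\{\tau>0\}$ whose marginals $\mu_0,\mu_1$ have bounded densities. Then there is a probability measure $\eta$ on triples $(x,x',x'')$, with marginals $\mu_0,\mu_\lambda,\mu_1$, such that
\begin{gather}
\tau(x,x')=\lambda\tau(x,x''),\qquad\tau(x',x'')=(1-\lambda)\tau(x,x'')\qquad\eta\text{-a.e.},\label{eq:between}\\
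\int\log\tau(x,x'')\,d\eta\ge\int\log\tau\,d\pi,\qquad
\cU(\mu_\lambda)\ge(1-\lambda)\,\cU(\mu_0)+\lambda\,\cU(\mu_1).\nonumber
\end{gather}
\end{definition}

\begin{lemma}\label{lem:Tsmooth}
$(M,\tau,\mm)$ has property {\rm(T)}.
\end{lemma}

\begin{proof}
We use the following theorem (\cite[Theorem 3.1]{CM24}, after \cite{Mc,MoSu}). Let $p\in(0,1)$, and suppose that two compactly supported measures of finite entropy have a coupling which maximizes $\int\tau^p$ among causal couplings and is concentrated on $\{\tau>0\}$. Then $\cU$ is concave along some optimal displacement interpolation between them.

Let $\pi_p$ maximize $\int\tau^p$ among the causal couplings of $\mu_0,\mu_1$. Since $\tau$ is bounded on the supports and $\int\tau^pd\pi\to1$, we have $\pi_p(\{\tau>0\})\to1$ as $p\to0$. The normalized restriction of $\pi_p$ to $\{\tau>0\}$ is optimal between its marginals, whose densities are bounded and converge in $L^1$ to those of $\mu_0,\mu_1$. The theorem gives plans $\eta_p$ on triples, supported in a fixed compact set, which satisfy \eqref{eq:between}, the entropy inequality, and $\int\tau^pd\eta_p\ge\int\tau^pd\pi$. Let $\eta$ be a weak limit. As $(\tau^q-1)/q$ decreases to $\log\tau$ when $q\downarrow0$, we have $\int(\tau^q-1)/q\,d\eta\ge\int\log\tau\,d\pi$ for every $q>0$. Now let $q\to0$.
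\end{proof}

In a cone, \eqref{eq:between} is rigid. Suppose that it holds for $(r,z),(r',z'),(r'',z'')$ with $\tau_C>0$. In the Minkowski plane $\R^{1,1}$, take the points $P,P',P''$ with radii $r,r',r''$ and hyperbolic angles $0$, $\sfd(z,z')$, $\sfd(z,z')+\sfd(z',z'')$. The reverse triangle inequality in $\R^{1,1}$ and the strict monotonicity of $\tau_d$ in $d$ give
\begin{equation}\label{eq:collinear}
\sfd(z,z')+\sfd(z',z'')=\sfd(z,z''),\qquad P'=(1-\lambda)P+\lambda P''.
\end{equation}

\subsection{Riemannian curvature-dimension conditions}

Let $(Z,\sfd,\mm_Z)$ be proper and geodesic, with $\mm_Z$ of full support. It is $\RCD(K,N)$ if it is $\CD(K,N)$ and infinitesimally Hilbertian, the latter meaning that $f\mapsto\int|\nabla f|^2d\mm_Z$ is a quadratic form. Here $|\nabla f|$ is the minimal weak upper gradient. We shall use the following facts.

\begin{enumerate}
\item[(F1)] $|\nabla f|$ is local and is bounded by the slope $\lip f$. The energy $\int|\nabla f|^2$ is lower semicontinuous, also on open subsets. It is the $L^2$-relaxation of $\int(\lip_af)^2$ over Lipschitz functions of bounded support, where $\lip_af(z):=\lim_{r\to0}\operatorname{Lip}(f|_{B_r(z)})$ \cite{AGS}.

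\item[(F2)] Suppose that $Z$ is infinitesimally Hilbertian, and that any two measures in $\mathcal P_2(Z)$ of finite entropy, at Wasserstein distance $W>0$, are joined by a $W_2$-geodesic with
\begin{equation}\label{eq:CDe}
\cU(\mu_s)\ge\frac{\sinh((1-s)\kappa W)}{\sinh(\kappa W)}\,\cU(\mu_0)+\frac{\sinh(s\kappa W)}{\sinh(\kappa W)}\,\cU(\mu_1).
\end{equation}
Then $Z$ is $\RCD(-N\kappa^2,N)$ \cite{EKS,CMi,Li} and essentially non-branching \cite{RS}.

\item[(F3)] Let $Z$ be $\RCD(K,N)$ and let $\phi$ be $1$-Lipschitz. Up to a null set, the transport set of $\phi$ is partitioned into geodesics $X_q$ (needles) on which $\phi$ is an arclength parameter. If $z\in X_q$ and $|\phi(z)-\phi(z')|=\sfd(z,z')$, then $z'\in\overline{X_q}$. On the transport set $\mm_Z=\int h_q\mathcal H^1\llcorner_{X_q}\,dq$, with $h_q$ positive and continuous in the interior of $X_q$. If, for every $\phi$, almost every $h_q$ is a $\CD(K',N')$ density, where $N'>1$, then $Z$ is $\CD(K',N')$ \cite{CM17,CMi,Li}.
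\end{enumerate}

\section{A foliation of almost constant mean curvature}\label{S:foliation}

\textbf{Standing assumptions.} In Sections \ref{S:foliation}--\ref{S:RCD} we consider a sequence $(M_j,g_j,V_j)$ of spacetimes as in the introduction. All volumes and areas in $M_j$ are divided by a constant depending on $j$, and $\mm$ is the normalized volume. We assume that
\begin{equation}\label{eq:standing}
A(s)\to s^n,\qquad A^*(s)\to s^n\qquad\text{for every }s>0.
\end{equation}
In particular $\mm(S_s)\to s^N/N$. The index $j$ is mostly omitted, limits refer to $j\to\infty$, and subsequences are taken without relabelling. Constants $C$ do not depend on $j$. A parameter tends to its limit \emph{slowly} if it is chosen by a diagonal argument, so that convergences already proved for each fixed value remain valid.

\begin{proposition}\label{prop:foliation}
There are $T_j\to\infty$ and regions $\Omega_j\simeq[T_j^{-1},T_j]\times\Sigma$ of $M_j$, foliated by compact Cauchy hypersurfaces $\Sigma_u=\{u\}\times\Sigma$, on which
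\[
g=-L^2du^2+g_u,\qquad 0<L\le1,\qquad t\le u,\qquad\mm=LJu^n\,du\otimes\qq .
\]
Here $\qq$ is the normalized area measure of $\Sigma_1$, and the last identity defines $J$. Moreover, there are Borel sets $E_j\subset\Sigma$ such that:
\begin{enumerate}
\item[\rm(a)] $\int_{\Omega_j}e\,d\mm\to0$, where $e:=(L^{-1}-1)+|uK-\Id|+u|\nabla^{\Sigma_u}\log L|$;
\item[\rm(b)] $\sup_u(|J-1|+|t-u|)+\int(1-L)\,du\to0$ along the curves $u\mapsto(u,a)$, uniformly in $a\in E_j$;
\item[\rm(c)] $\mm(S_T\setminus\Omega_j')\to0$ for every $T$, where $\Omega'_j:=[T_j^{-1},T_j]\times E_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: construction of the leaves.}
Let $\vartheta$ be a Cauchy temporal function with $V=\{\vartheta=0\}$ \cite{BS}. Choose $\beta>1$ with $\mm(S_j\cap\{\vartheta\ge\beta-1\})\le1/j$. On the slab $\{-\kappa<\vartheta<\beta+1\}$ set
\[
\psi:=\frac{\eta\,\vartheta}{(\vartheta+\kappa)(\beta+1-\vartheta)}.
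\]
As a function of $\vartheta$, it has positive derivative and tends to $\mp\infty$ at the two ends. Also $\psi'\ge(4/\kappa-1)|\psi|$ on the collar $\{-\kappa<\vartheta\le0\}$. Take $\kappa$ so small that the collar has measure at most $1/j$, lies in a normal collar on which $h_\alpha\le1+1/j$, and satisfies $v\psi\ge2j|\psi|$ for all future unit timelike vectors $v$. Then take $\eta>0$ so small that $\psi\le1/j$ on $\{\vartheta\le\beta\}$.

We use the following existence theorem \cite{Ge83,Ba,Ge00}. If a slab is bounded by two compact spacelike Cauchy hypersurfaces, and a smooth function is smaller than $H$ on the past one and larger than $H$ on the future one, then it is the mean curvature of some smooth spacelike Cauchy hypersurface in the slab. Level sets of $\vartheta$ near the two ends are such barriers for $\lambda+\psi$. Hence, for each $\lambda\in\R$, there is a Cauchy hypersurface $\Sigma^\lambda$ with $H=\lambda+\psi$.

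If $\lambda_1\ge\lambda_2$, then $\Sigma^{\lambda_1}$ does not meet $I^+(\Sigma^{\lambda_2})$. Otherwise, as in \cite{BF}, the second variation along a longest geodesic from $p\in\Sigma^{\lambda_2}$ to $q\in\Sigma^{\lambda_1}$ gives $\lambda_1+\psi(q)\le\lambda_2+\psi(p)$, whereas $\psi(q)>\psi(p)$. In particular $\Sigma^\lambda$ is unique. The linearization of $H-\psi$ is the operator $\Delta-(|K|^2+\Ric(\nu,\nu)+\nu\psi)$, which is invertible. By the implicit function theorem and the maximum principle, $\Sigma^\lambda$ depends smoothly on $\lambda$ and moves to the future with positive speed as $\lambda$ decreases. Comparing mean curvatures at the extrema of $\vartheta$ on $\Sigma^\lambda$ shows that the leaves approach the two ends as $\lambda\to\pm\infty$. So they foliate the slab.

For $u\ge1/j$ put $\Sigma_u:=\Sigma^{n/u}$, and identify the leaves along their orthogonal trajectories. Let $\cA(u)$ be the normalized area of $\Sigma_u$. By Lemma \ref{lem:area},
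\begin{equation}\label{eq:upper}
t\le u\ \text{ on }\Sigma_u,\qquad\cA(u)\le(1+1/j)A^*(u).
\end{equation}

\emph{Step 2: the lapse.}
We adapt the computation of \cite{FM,An}. Differentiating $H=n/u+\psi$ gives
\[
\Delta L=QL-\frac n{u^2}(1-L),\qquad
Q:=\Big|K-\frac\Id u\Big|^2+\frac{2\psi}u+\nu\psi+\Ric(\nu,\nu).
\]
By the choice of $\kappa$, we have $Q\ge|K-\Id/u|^2+2\psi_+/u$. Hence $L\le1$ by the maximum principle. Put $\cD(u):=\int_{\Sigma_u}(1-L)$. Testing the equation with $1$ and with $1-L$, we get
\begin{equation}\label{eq:lapse}
\int_{\Sigma_u}|\nabla L|^2\le\int_{\Sigma_u}QL=\frac n{u^2}\cD(u).
\end{equation}
Therefore $\cA'=\int_{\Sigma_u}L(n/u+\psi)\le\frac nu(\cA-\cD)+\frac n{2u}\cD$. So $\cV(u):=\cA(u)/u^n$ satisfies
\begin{equation}\label{eq:monotone}
\cV'\le-\frac n{2u^N}\,\cD\le0.
\end{equation}

\emph{Step 3: $\cV(u)\to1$ for every $u>0$.}
By Helly's theorem and \eqref{eq:upper}, $\cV$ converges pointwise to a non-increasing function $\cV_*\le1$. Fix $u>1$. Let $\zeta=\zeta_1(t)\zeta_2(\vartheta)$, where $\zeta_1$ and $\zeta_2$ decrease linearly from $1$ to $0$ on $[u,u+1]$ and on $[\beta-1,\beta]$ respectively, and are constant elsewhere. Since $\nu t\ge1$ a.e.\ on $I^+(V)$, we have $-\int\nu\zeta\,d\mm\ge u^n-o(1)$.

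Let $P$ be the part of the slab in the past of $\Sigma_u$. The function $\operatorname{div}\nu-\psi$ is at least $n/u$ on $P$ and at most $n/u$ elsewhere. The divergence theorem gives
\begin{align*}
-\int\nu\zeta\,d\mm-\cA(u)&=\int(\zeta-1_P)\operatorname{div}\nu\,d\mm
\le\int(\zeta-1_P)\Big(\frac nu+\psi\Big)d\mm\\
&\le\frac nu\big(\mm(S_{u+1})-\mm(P)\big)+o(1),
\end{align*}
because $(\zeta-1_P)\psi\le\zeta/j$. By \eqref{eq:monotone},
\[
\mm(P)\ge\int_{\sqrt u}^u(\cA-\cD)\ge\cV(u)\frac{u^N-u^{N/2}}N-\frac2nu^N\big(\cV(\sqrt u)-\cV(u)\big).
\]
Combine these inequalities, divide by $u^n$, and let first $j$ and then $u$ tend to infinity. We obtain $\cV_*(\infty)\ge1-\frac nN+\frac nN\cV_*(\infty)$, that is, $\cV_*(\infty)\ge1$. Hence $\cV_*\equiv1$.

\emph{Step 4: conclusion.}
Fix $T$ and work on $\{1/T\le u\le T\}$. By Step 3 and \eqref{eq:monotone}, $\int\cD\,du\to0$. By \eqref{eq:lapse} and Cauchy--Schwarz,
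\[
\int e\,d\mm\le C\int\big(\cD+\sqrt{\cA\cD}\big)\,du\to0 .
\]
Next, $J(1,\cdot)=1$ and $|\partial_uJ|=|LH-n/u|J\le\frac nu\,eLJ$. So $\iint|\partial_uJ|\,du\,d\qq\to0$, and $\sup_u|J-1|+\int(1-L)\,du\to0$ in $\qq$-measure.

The set $\{1/T<u<s\}$ is contained in the union of $S_s$ and the collar, and its measure tends to $(s^N-T^{-N})/N$. As $T$ is arbitrary, these sets asymptotically exhaust $S_s$, for every $s$. Thus $u-t\to0$ in measure. Since $t$ is monotone along the trajectories, $\sup_u|t-u|\to0$ in $\qq$-measure. Now let $T=T_j\to\infty$ slowly, and let $E_j$ be the set on which the errors are below a threshold tending slowly to zero.
\end{proof}

\section{The future of a typical event}\label{S:limit}

\subsection{Localization}

The future of an event may carry a vanishing fraction of the total volume. We need the errors to be small \emph{relative to that future}. For $\rho>0$ put
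\[
m_\rho(y):=\mm\big(I^+(y)\cap\{t<t(y)+\rho\}\big).
\]

\begin{lemma}\label{lem:local}
Let $B_j\subset S_1$ be Borel sets with $\inf_j\mm(B_j)>0$. There are $s_0>0$, points $p=p_j\in S_1$ with $t(p)\ge s_0$ and, for each integer $T\ge2$, Borel sets
\[
U^T\subset F^T:=I^+(p)\cap S_T,\qquad U^T\subset\{s_0\le u\le T\},
\]
such that the following holds after dividing $\mm$ and $\qq$ by $\mm(F^2)$:
\begin{enumerate}
\item[\rm(a)] $\liminf\mm(B_j\cap F^2)>0$ and $\limsup\mm(F^T)<\infty$;
\item[\rm(b)] $J^-(U^T)\cap I^+(p)=U^T$, so that $U^T$ is causally convex, and
\[
\mm\big(F^T\setminus(U^T\cap\Omega'_j)\big)\to0,\qquad\int_{U^T}e\,d\mm\to0;
\]
\item[\rm(c)] $\lim_{\eta\to0}\limsup_j\mm(\{y\in F^T:m_\rho(y)<\eta\})=0$ for every $\rho>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $T$ and let $v(x)=v_T(x):=\mm(I^+(x)\cap S_T)$. On $S_T\times S_T$ consider the measure
\[
\PP:=v(x)^{-1}1_{\{x\ll y\}}\,\mm(dx)\,\mm(dy),
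\]
whose first marginal is $\mm\llcorner_{S_T}$. Put $z:=\gamma_{xy}(\lambda)$. The two inequalities \eqref{eq:MCP} give
\begin{equation}\label{eq:P}
(x,z)_\sharp\PP\le\lambda^{-N}\PP,\qquad
\int\phi(z)\frac{v(x)}{v(z)}\,d\PP\le(1-\lambda)^{-N}\int_{S_T}\phi\,d\mm .
\end{equation}
Since the total masses agree, $(x,z)_\sharp\PP$ is within $C(1-\lambda)$ of $\PP$ in total variation. Since $v(z)\le v(x)$, in the same way $z_\sharp\PP$ is within $C\lambda$ of $\mm\llcorner_{S_T}$. For Borel $B\subset S_T$, $\eta>0$ and all $\lambda\in(0,1)$ we deduce
\begin{gather}
\PP\big(y\in B\text{ or }v(y)<\eta v(x)\big)\le C(1-\lambda)^{-N}(\mm(B)+\eta)+C(1-\lambda),\label{eq:P1}\\
\PP(y\in B)\ge\lambda^N(\mm(B)-C\lambda).\label{eq:P2}
\end{gather}
We also get $\int(t(z)-t(x))\,d\PP\le C\lambda$, with a non-negative integrand. So, for $x$ outside a set of measure $C\lambda/\rho$, at least half of the points $y$ satisfy $t(z)<t(x)+\rho$. By \eqref{eq:MCP},
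\begin{equation}\label{eq:P3}
\mm\big(\{x\in S_T:m_\rho(x)<\tfrac12\lambda^Nv(x)\}\big)\le C\lambda/\rho .
\end{equation}

The second marginal of $\PP$ has density $k(y)=\int_{S_T\cap I^-(y)}v^{-1}d\mm$, which is non-decreasing along causal curves. Choose $\Lambda_j\to\infty$ with $\Lambda_j\int_{\Omega_j}e\,d\mm\to0$, and set $O^T:=S_T\cap I^-(\Sigma_T)\cap\{k\le\Lambda_j\}$. Then $\mm(S_T\setminus(O^T\cap\Omega'_j))\to0$. By \eqref{eq:P1} and the bound on $k$,
\begin{equation}\label{eq:P4}
\PP(y\notin O^T\cap\Omega'_j)\to0,\qquad\int(e1_{O^T\cap\Omega_j})(y)\,d\PP\to0.
\end{equation}

We now select $p$, and set $U^T:=O^T\cap I^+(p)$. By \eqref{eq:P2} with $T=2$, there is $c>0$ such that the points $p\in S_1$ with $\mm(B_j\cap I^+(p))\ge c\,v_2(p)$ have measure at least $c$. The remaining requirements amount to countably many conditions on $p$. By Markov's inequality, each can be made to fail only on a set of arbitrarily small prescribed measure, for large $j$:
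\begin{itemize}
\item $t(p)\ge s_0$, by taking $s_0$ small;
\item $v_T(p)\le C_Tv_2(p)$, by \eqref{eq:P3}, since $m_1(p)\le v_2(p)$;
\item the limits in (b), by \eqref{eq:P4};
\item the bounds in (c), by \eqref{eq:P1} applied to the set in \eqref{eq:P3}.
\end{itemize}
Choose the prescribed measures with sum less than $c$ and diagonalize. The inclusion $U^T\subset\{s_0\le u\le T\}$ follows from $t\le u$.
\end{proof}

From now on we use the normalization of Lemma \ref{lem:local}. A \emph{line} is an element $a\in E_j$, identified with the curve $s\mapsto(s,a)$. Set
\[
\sigma(a):=\inf\{s:p\ll(s,a)\}\ge s_0,\qquad E^T:=\{a\in E_j:\sigma(a)<T\}.
\]
Proposition \ref{prop:foliation}(b) and Lemma \ref{lem:local} show that $\qq(E^T)$ stays bounded. They also show that $\mm\llcorner_{F^T}$ and $\mm\llcorner_{U^T}$ differ by $o(1)$ in total variation from
\begin{equation}\label{eq:model}
s^n\,ds\otimes\qq\quad\text{restricted to}\quad\{(s,a):a\in E^T,\ \sigma(a)<s<T\}.
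\end{equation}
A line in $E^T$ meets $U^T$ in an interval starting at $\sigma(a)$, whose other end tends to $T$ in $\qq$-measure. Finally, $\tau(x,y)\le(u(y)-u(x))_+$ on $\Omega_j$, and on every line
\begin{equation}\label{eq:vertical}
\tau((s,a),(s',a))\ge s'-s-o(1).
\end{equation}

\subsection{The law of cosines}

For $x,y\in\Omega_j$ define
\[
c_x(y):=\frac{u(x)^2+u(y)^2-\tau(x,y)^2}{2u(x)u(y)}\ge1 .
\]
For timelike related points of a cone, this is the hyperbolic cosine of the distance between their projections. Along a future-directed unit-speed timelike geodesic put $w:=-g(\nu,\dot\gamma)\ge1$.

\begin{lemma}\label{lem:ODE}
For all $\ve,T>0$ there is $C_0=C_0(\ve,T,s_0)$ with the following property. Let $\gamma$ be a timelike geodesic in $\{s_0\le u\le T\}$ from $x$ to $y$, of length $\ell\ge\ve$, with $\mathcal E:=\int_\gamma e\le1/C_0$. Then $w\le C_0$ on $\gamma$. Moreover, up to errors tending uniformly to zero with $\mathcal E$,
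\begin{gather*}
\ell\,w(y)=u(y)-u(x)c_x(y),\qquad\ell\,w(x)=u(y)c_x(y)-u(x),\\
\int_\gamma\frac{\sqrt{w^2-1}}u=\arccosh c_x(y).
\end{gather*}
\end{lemma}

\begin{proof}
Write $\dot\gamma=w\nu+v$, so that $|v|^2=w^2-1$. Then $\dot u=w/L$ and
\[
(uw)^{\boldsymbol\cdot}=w^2/L-u\,g(Kv,v)-uw\,v(\log L).
\]
Hence $|\dot u-w|\le ew$ and $|(uw)^{\boldsymbol\cdot}-1|\le ew^2$. Since $\ell\le\int_\gamma w\le T$, we have $w\le T/\ve$ at some point. Starting there, a continuity argument gives $uw\le T^2/\ve+T+1$ on all of $\gamma$, if $\mathcal E$ is small. So $(u,w)$ is within $O(\mathcal E)$ of a solution of $\dot u=w$, $(uw)^{\boldsymbol\cdot}=1$. These solutions describe the straight lines of $\R^{1,1}$ in polar coordinates, and for them the three identities are exact.
\end{proof}

By \eqref{eq:segment}, $\mathcal E$ is small for most geodesics. To integrate derivatives of $\tau$, we must also exclude that the remaining geodesics contribute through very large boosts. For $x\in U^T$ write $f=\tau(x,\cdot)$, $Y=-\nabla f$ and $w=\nu f$.

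\begin{lemma}[Boosts do not concentrate]\label{lem:boost}
Let $\phi$ be locally Lipschitz and non-decreasing along causal curves, with $0\le\phi\le T$ on $U^T$. Then, for every $x\in U^T$,
\[
\int_{U^T\cap\{f>2\ve,\ w>C_0\}}Y\phi\,d\mm\le C(\ve,T)\int_{U^T}e\,d\mm .
\]
\end{lemma}

\begin{proof}
Use polar coordinates at $x$, and follow each geodesic as long as it maximizes and stays in $U^T$. Suppose that it meets the domain of integration, and let $s_1\ge2\ve$ be the infimum of the corresponding parameters. By Lemma \ref{lem:ODE}, $\int_\ve^{s_1}e\,ds\ge1/C_0$. The density satisfies $h(s')\le(T/\ve)^nh(s)$ for $\ve\le s\le s'$. Since $Y\phi\ge0$ and $\int Y\phi\,ds\le T$,
\[
\int_{s\ge s_1}(Y\phi)\,h\,ds\le T(T/\ve)^n\inf_{[\ve,s_1]}h\le C_0T(T/\ve)^n\int_\ve^{s_1}e\,h\,ds .
\]
Integrate over the initial directions.
\end{proof}

Let $D:=u\nabla^{\Sigma_u}$, and let $Y^\perp$ be the component of $Y$ tangent to the leaves. Almost everywhere on $I^+(x)$,
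\begin{equation}\label{eq:derivatives}
\nu c_x=\frac{(u-u(x)c_x)/L-fw}{u(x)\,u},\qquad Dc_x=\frac{fY^\perp}{u(x)} .
\end{equation}
Consider the error function
\[
\cR_x:=|fw-u+u(x)c_x|+|Yu-w|+|\nu c_x|+\Big||Dc_x|-\sqrt{c_x^2-1}\Big| .
\]

\begin{lemma}\label{lem:L1}
For all $\ve$ and $T$, $\displaystyle\iint_{\{x,y\in U^T,\ \tau(x,y)>\ve\}}\cR_x(y)\,\mm(dx)\,\mm(dy)\to0$.
\end{lemma}

\begin{proof}
The first term of $\cR_x$ tends to zero in measure, by \eqref{eq:segment} and Lemma \ref{lem:ODE}. So do the others, by \eqref{eq:derivatives}, the convergence $L\to1$ in measure, and the identity $(u-u(x)c_x)^2-f^2=u(x)^2(c_x^2-1)$. Moreover $\cR_x\le Cw/L=C\,Yu$. Where $w\le C_0$, this is at most $C(1+e)$. Where $w>C_0$, its integral tends to zero by Lemma \ref{lem:boost} with $\phi=u$ and $\ve/2$ in place of $\ve$.
\end{proof}

Using polar coordinates at $y$, the same proof shows that the second identity of Lemma \ref{lem:ODE} also holds up to an error tending to zero in $L^1$.

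We say that a statement about $k$ lines holds \emph{generically} if, for each $T$, its error terms tend to zero in $\qq^{\otimes k}$-measure on $(E^T)^k$. Relations between quantities in $[0,\infty]$ are understood after truncation at an arbitrary fixed height. Define
\[
\varrho(a,b):=\inf\{d>0:\ (2\sigma(a),a)\ll(2\sigma(a)e^d,b)\}\in[0,\infty].
\]

\begin{proposition}[Law of cosines]\label{prop:cosines}
For all $\ve$ and $T$, generically
\[
\sup_{\sigma(a)+\ve\le s\le s'\le T}\big|\tau((s,a),(s',b))-\tau_{\varrho(a,b)}(s,s')\big|=o(1).
\]
\end{proposition}

\begin{proof}
Put $f(s,s'):=\tau((s,a),(s',b))$ and $c:=(s^2+s'^2-f^2)/(2ss')$. The function $f$ is non-increasing in $s$ and non-decreasing in $s'$, and $\partial_{s'}f=Lw$. We claim that generically
\begin{equation}\label{eq:twolines}
\iint_{\{f>\ve\}}\big(|f\partial_{s'}f-(s'-sc)|+|f\partial_sf-(s-s'c)|\big)\,ds\,ds'=o(1),
\end{equation}
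where both points range over $U^T$. For the first term, Lemma \ref{lem:L1} and Proposition \ref{prop:foliation}(b) give this with the additional weight $L(s,a)$. The weight can be dropped, because $\int(1-L)\,ds\to0$ and the integral in $s'$ is bounded by monotonicity. The second term is treated in the same way.

It now suffices to prove the assertion along a subsequence of any sequence of pairs such that $\sigma(a)\to\sigma_*$ and, for all $\ve$ and all large $T$, \eqref{eq:twolines} holds and both lines stay in $U^T$ until time $T-o(1)$. By monotonicity, $f\to f_*$ in $L^1_{\rm loc}(\{s>\sigma_*\})$ along a subsequence. By \eqref{eq:twolines}, $\max(f_*^2,\ve^2)$ is locally Lipschitz, uniformly in $\ve$. So $f_*$ is continuous, and monotonicity makes the convergence locally uniform.

On $\{f_*>0\}$, the limit of \eqref{eq:twolines} says that $c$ is locally constant. This set is connected, by monotonicity. If it is not empty, then $f_*=\tau_d$ on it for some $d\ge0$. It is then open and closed in the connected set $\{s>\sigma_*,\ s'>se^d\}$, hence equal to it. In all cases $f_*=\tau_d$ for some $d\in[0,\infty]$. By \eqref{eq:vertical}, $(s,a)\ll(s',b)$ implies $f(s,s'+\ve)\ge\ve-o(1)$. Therefore $\varrho(a,b)\to d$.
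\end{proof}

As in the last step of the proof, for $s\ge\sigma(a)+\ve$ the line $b$ generically enters $I^+((s,a))$ at time $se^{\varrho(a,b)}+o(1)$.

\subsection{Construction of the cross-section}

We shall use the following elementary observation:
\begin{equation}\label{eq:late}
u\ge2e^Ru(x)\ \text{ and }\ c_x\le\cosh R\quad\Longrightarrow\quad\tau(x,\cdot)\ge u(x)\ge s_0 .
\end{equation}
Thus, if $\Phi\in C^1([1,\infty))$ is constant on $[\cosh R,\infty)$, then at late times $\Phi(c_x)$ is locally Lipschitz and Lemma \ref{lem:L1} controls its derivatives.

\begin{lemma}\label{lem:metric}
\begin{enumerate}
\item[\rm(a)] Generically, $\varrho(a,b')\le\varrho(a,b)+\varrho(b,b')+o(1)$.
\item[\rm(b)] For all $\rho$ and $T$,
\[
\lim_{\eta\to0}\limsup_j\ \qq\big(\{a\in E^T:\ \qq(\{\varrho(a,\cdot)<\rho\})<\eta\}\big)=0 .
\]
\item[\rm(c)] Generically, $\varrho(a,b)=\varrho(b,a)+o(1)$.
\end{enumerate}
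\end{lemma}

\begin{proof}
(a) follows from the formula for the entrance times and the transitivity of $\ll$.

(b) Take $x=(s,a)$ with $\sigma(a)+1<s<\sigma(a)+2$. If $m_{\rho/2}(x)\ge\eta$, then by \eqref{eq:model} the lines entering $I^+(x)$ before time $s+\rho/2+o(1)$ have measure at least $\eta/C-o(1)$. Generically they satisfy $\varrho(a,\cdot)<\rho$. Now apply Lemma \ref{lem:local}(c).

(c) Fix $R$ and $T_0$. Take $\Phi$ as above such that $d\mapsto\Phi(\cosh d)$ is $1$-Lipschitz and uniformly close to $\min(d,R)$. For $u(x)\le T_0$, consider $\phi:=\Phi(c_x)$ on the causally convex set $U^T\cap\{u\ge2e^RT_0\}$. There
\[
e':=|\nu\phi|+(|D\phi|-1)_+\le C\,\cR_x1_{\{f\ge s_0\}} .
\]
By \eqref{eq:segment}, $\phi$ is differentiable at almost every point of almost every maximizing geodesic, and there $|\dot\phi|\le\sqrt{w^2-1}/u+Cwe'$. Apply \eqref{eq:segment} to $e+e'$, and use Lemmas \ref{lem:ODE} and \ref{lem:L1}. We obtain
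\[
|\phi(y)-\phi(y')|\le\arccosh c_y(y')+o(1),
\]
in measure on the triples $(x,y,y')$ with $\tau(y,y')>\ve$. Since $T_0$ and $T$ are arbitrary, Proposition \ref{prop:cosines} turns this into the generic inequality
\[
\varrho(a,b)\le\varrho(a,b')+\varrho(b,b')+o(1).
\]
By (a), the right-hand side is at most $2\varrho(a,b')+\varrho(b,a)+o(1)$. By (b), for most $a$ we may take $b'$ in a set of definite measure on which $\varrho(a,b')<\rho$. Letting $\rho\to0$ gives $\varrho(a,b)\le\varrho(b,a)+o(1)$.
\end{proof}

\begin{proposition}\label{prop:limit}
There are points $x^0=x_j^0\in B_j$ with $t(x^0)\to r_0>0$, and a complete separable pointed metric space $(Z,\sfd,z_0)$ with a non-zero Borel measure $\mm_Z$, finite on bounded sets, such that the following holds. Let $\cF:=\{\tau_C((r_0,z_0),\cdot)>0\}$. There are Borel sets $G_j\subset I^+(x^0)$ and Borel maps $\Psi_j:G_j\to\cF$ such that, for every $T$:
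\begin{enumerate}
\item[\rm(a)] $\mm\big((I^+(x^0)\cap S_T)\setminus G_j\big)\to0$;
\item[\rm(b)] $\sup_{x,y\in G_j}|\tau(x,y)-\tau_C(\Psi_jx,\Psi_jy)|\to0$ and $\sup_{G_j}|t-r\circ\Psi_j|\to0$;
\item[\rm(c)] $(\Psi_j)_\sharp(\mm\llcorner_{G_j\cap S_T})\to\mm_C\llcorner_{\cF\cap\{r<T\}}$ weakly.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: reference lines.}
We use random sampling, in the spirit of \cite{GPW}. Draw $x^0=(s^0,a^0)$ according to $\mm$ from $B_j\cap U^2\cap\Omega_j'$. Independently, for $i\ge1$, draw $a^i$ according to $\qq$ from $E^{T(i)}$, where $T(i)$ takes each integer value $\ge2$ infinitely often. Put $x^i:=(s^i,a^i)$, with $s^i$ uniform in $(\sigma(a^i)+1,\sigma(a^i)+2)$. By Fubini's theorem, Markov's inequality and a diagonal argument, we can fix outcomes such that:
\begin{enumerate}
\item[(S1)] Proposition \ref{prop:cosines} and Lemma \ref{lem:metric}(a),(c) remain true when some or all of the variables are replaced by lines $a^i$ with distinct indices;
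\item[(S2)] for each $i\ge0$, each $\ve$ and each large $T$, eventually $x^i\in U^T$, and the integral of $\cR_{x^i}$ over $U^T\cap\{\tau(x^i,\cdot)>\ve\}$ tends to zero;
\item[(S3)] $\lim_k\limsup_j\qq(\{b\in E^T:\min_{i\le k}\varrho(a^i,b)\ge\rho\})=0$ for all $\rho,T$;
\item[(S4)] $s^0-\sigma(a^0)$ and $\qq(\{\varrho(a^0,\cdot)<1\})$ stay bounded away from zero.
\end{enumerate}
For (S3) we use Lemma \ref{lem:metric}(b),(c): a subset of some $E^{T'}$ of measure at least $\eta$ is missed by $a^1,\dots,a^k$ with a probability that tends to zero as $k\to\infty$, uniformly in $j$.

We may assume that each $s^i$ converges, with $s^0\to r_0$, and that $\varrho(a^i,a^l)\to d_{il}\in[0,\infty]$. By (S1), $(d_{il})$ is an extended pseudo-distance. Let $Z$ be the completion of the metric space associated with $\{i:d_{0i}<\infty\}$, and let $z_i$ be the class of $i$.

\emph{Step 2: the measure.}
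Let $k_j\to\infty$ slowly, and let $\rho_j\to0$ more slowly still. Let $E_j^*$ be the set of lines $b$ with two properties. First, the statements (S1) involving $b$ and $a^0,\dots,a^{k_j}$ hold with error at most $\rho_j$, for $\ve=\rho_j$ and with $T$ and the truncation height equal to $1/\rho_j$. Second, $\varrho(a^i,b)<\rho_j$ for some $i\le k_j$ with $d_{0i}<\infty$. Put $\pi_j(b):=z_i$ for the least such $i$.

By (S1) and (S3), $\qq(\{\varrho(a^0,\cdot)<R\}\setminus E_j^*)\to0$ for every $R$. For each fixed $z_l$,
\begin{equation}\label{eq:pij}
\varrho(a^l,b)=\sfd(z_l,\pi_j(b))+o(1)\qquad\text{uniformly in }b\in E_j^* .
\end{equation}
Since $\varrho(a^0,b)<R$ implies $\sigma(b)\le2\sigma(a^0)e^R$, the measures $(\pi_j)_\sharp(\qq\llcorner_{E^*_j})$ are bounded on bounded sets. By (S3) and \eqref{eq:pij} they are tight there. Let $\mm_Z$ be a weak limit. It is non-zero by (S4).

\emph{Step 3: the maps.}
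Set $\Psi_j(s,b):=(s,\pi_j(b))$ and $\cF_m:=\{(r,z):r_0e^{\sfd(z_0,z)+1/m}\le r\le m\}$. Let $x=(s,b)$ and $y=(s',b')$ lie in $\Psi_j^{-1}(\cF_m)$, and let $a^i,a^l$ be the reference lines defining $\pi_j(b),\pi_j(b')$. The lines $b$ and $a^i$ enter $I^+(x^0)\subset I^+(p)$ at time $r_0e^{\sfd(z_0,z_i)}+o(1)$, which is smaller than $s$ by a definite amount. So, for small fixed $\ve$ and large $j$, the law of cosines gives
\[
(s-\ve,a^i)\ll x\ll(s+\ve,a^i),
\]
and likewise for $y$. Hence
\[
\tau\big((s+\ve,a^i),(s'-\ve,a^l)\big)\le\tau(x,y)\le\tau\big((s-\ve,a^i),(s'+\ve,a^l)\big).
\]
By (S1), or by \eqref{eq:vertical} if $i=l$, the outer terms are $\tau_{d_{il}}(s\pm\ve,s'\mp\ve)+o(1)$, uniformly in $x,y$. Together with Proposition \ref{prop:foliation}(b), this proves (b) on $\Psi_j^{-1}(\cF_m)$. Put $G_j:=\Psi_j^{-1}(\cF_{m_j})$, with $m_j\to\infty$ slowly. Then (a) and (c) follow from \eqref{eq:model} and the formula for the entrance times, because $\partial\cF$ is $\mm_C$-negligible.
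\end{proof}

\section{Curvature of the cross-section}\label{S:RCD}

\begin{theorem}\label{thm:RCD}
The space $(Z,\sfd,\mm_Z)$ of Proposition \ref{prop:limit} is $\RCD(-(n-1),n)$.
\end{theorem}

The proof occupies this section. We write $d_i:=\sfd(z_i,\cdot)$ and $c_i:=c_{x^i}$, and we define $f_i,Y_i,w_i$ accordingly.

\subsection{Laplacian comparison and transport in the limit}

Fix a ball $B\subset Z$ centred at $z_0$, and $R>\operatorname{diam}B+2$. Since $\lim s^i\le r_0e^{\sfd(z_0,z_i)}+2$, there is $T_1$ with $T_1>2e^R\lim s^i$ whenever $z_i\in B$. Fix an integer $T>2T_1$ and $0\le\chi\in C_c^\infty((T_1,2T_1))$ with $\int\chi(u)u^{n-1}du=1$. Set
\[
\bar\mm:=\chi(u)u^{-1}\,\mm\llcorner_{U^T}.
\]
An \emph{$i$-test function} is a $C^1$ function $\Xi$ of finitely many $c_l$ with $z_l\in B$, among them $c_i$, which does not depend on a variable once that variable exceeds $\cosh R$, and which vanishes for $c_i\ge\cosh R$. We also regard $\Xi$ as a function on $Z$, by substituting $\cosh d_l$ for $c_l$. By (S1), \eqref{eq:pij} and \eqref{eq:model}, $\Xi-\Xi\circ\pi_j\to0$ in $\bar\mm$-measure and $\int\Xi\,d\bar\mm\to\int_Z\Xi\,d\mm_Z$. For these two facts, continuity of $\Xi$ is enough.

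Put $X_i:=1_{\{w_i\le C_0\}}Dc_i$, with $C_0=C_0(s_0/3,T,s_0)$. On $\{c_i\le\cosh R\}$ this vector field is bounded, and $|X_i|-\sqrt{c_i^2-1}\to0$ in measure by (S2) and Lemma \ref{lem:boost}.

\begin{lemma}\label{lem:laplace}
For every $i$-test function $\Xi\ge0$,
\[
\limsup_j\Big(-\int\langle X_i,D\Xi\rangle\,d\bar\mm\Big)\le n\int_Z\Xi\cosh d_i\,d\mm_Z .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:late}, we may apply \eqref{eq:box} at $x^i$ to $\zeta=\chi(u)\Xi$. We have $|Y_i\zeta|\le CY_iu+C\sum_lY_i\max(f_l,s_0/2)$. So by Lemma \ref{lem:boost} the set $\{w_i>C_0\}$ contributes $o(1)$. On its complement, \eqref{eq:derivatives} and (S2) give
\[
f_iY_i\zeta=\chi'(u)\,(u-s^ic_i)\,\Xi+s^i\chi(u)u^{-1}\langle X_i,D\Xi\rangle+o_{L^1}(1).
\]
For a constant $c$, integration by parts gives $\int(\chi'(u)(u-s^ic)+N\chi(u))u^n\,du=ns^ic$. Pass to the limit and divide by $s^i$.
\end{proof}

Take $\Xi=\omega(d_i)$, with $\omega\ge0$ non-increasing and constant near $0$. We get
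\[
-\int\omega'(d_i)\sinh d_i\,d\mm_Z\le n\int\omega(d_i)\cosh d_i\,d\mm_Z .
\]
This says that $I(r):=\int_{B_r(z_i)}\cosh d_i\,d\mm_Z$ satisfies $I'\tanh r\le nI$ in the sense of distributions. So $I(r)/\sinh^nr$ is non-increasing. Since $B$ and $R$ are arbitrary and the $z_i$ are dense, $\mm_Z$ has full support, is doubling at bounded scales, and has at most exponential growth. In particular $Z$ is proper.

\begin{lemma}\label{lem:Tcone}
$C(Z)$ has property {\rm(T)}, and $Z$ is geodesic.
\end{lemma}

\begin{proof}
Property (T) is invariant under the dilations $r\mapsto\Lambda r$. So we may assume that $\pi$ is supported in $\cF\times\cF$. Partition a neighbourhood of the supports of its marginals into finitely many small cells $Q$ with negligible boundaries. Let $\mathfrak u^Q_j$ be the normalized restriction of $\mm$ to $\Psi_j^{-1}(Q)$. Apply Lemma \ref{lem:Tsmooth} to the plan $\sum\pi(Q\times Q')\,\mathfrak u_j^Q\otimes\mathfrak u_j^{Q'}$, and let the mesh tend to zero slowly.

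By Proposition \ref{prop:limit} and Jensen's inequality, the entropies of the outer marginals have upper limits at most $\Ent(\mu_0|\mm_C)$ and $\Ent(\mu_1|\mm_C)$. Thus the middle marginals have entropy bounded above. They are concentrated on $I^+(x^0)\cap S_{T'}$ for a fixed $T'$, a set of bounded measure. Hence they give vanishing mass to the complement of $G_j$. Push the plans forward by $\Psi_j$ and take a weak limit. It has the required properties, by Proposition \ref{prop:limit}(b),(c) and the upper semicontinuity of $\log\tau_C$ and of $\cU$.

Now apply (T) to measures concentrating at $(1,z)$ and $(r,z'')$, with $r>e^{\sfd(z,z'')}$ and $\lambda=1/(1+r)$. By properness and \eqref{eq:collinear}, $z$ and $z''$ have a midpoint.
\end{proof}

\subsection{Infinitesimal Hilbertianity}

\begin{lemma}\label{lem:parallelogram}
Let $z_k,z_l$ be reference points and $\phi_\pm:=\cosh d_k\pm\cosh d_l$. Then
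\[
(\lip\phi_+)^2+(\lip\phi_-)^2\le2\sinh^2d_k+2\sinh^2d_l\qquad\mm_Z\text{-a.e.}
\]
\end{lemma}

\begin{proof}
Let $B$ contain $z_k$ and $z_l$. On $M_j$ put $\phi_\pm:=\Phi(c_k)\pm\Phi(c_l)$, where $\Phi(c)=c$ for $c\le\cosh(R-1)$ and $\Phi$ is constant beyond $\cosh R$. By (S2), $|D\phi_\pm|$ is bounded up to $o_{L^1}(1)$. So on $B$ the measures $(\pi_j)_\sharp(|D\phi_\pm|\bar\mm)$ converge weakly to $g_\pm\mm_Z$, with $g_\pm$ bounded. For each unit vector $(\lambda_+,\lambda_-)$, the parallelogram law on the leaves gives
\[
\lambda_+|D\phi_+|+\lambda_-|D\phi_-|\le\big(2|D\Phi(c_k)|^2+2|D\Phi(c_l)|^2\big)^{1/2}.
\]
In the limit, $g_+^2+g_-^2\le2\sinh^2d_k+2\sinh^2d_l$ a.e.\ on $B$. Dropping the sign, it remains to show that $\lip\phi(z)\le g(z)$ at each Lebesgue point $z\in B$ of $g$.

Suppose not. After replacing $\phi$ by $-\phi$ if necessary, there are $\Lambda>g(z)$, $\kappa>0$ and points $y$, with $r:=\sfd(z,y)$ arbitrarily small, such that $\phi(y)-\phi(z)>(\Lambda+3\kappa)r$. Fix $\theta\in(0,\frac12)$ with $2\theta(\operatorname{Lip}(\phi|_B)+\Lambda)<\kappa$, and choose $z_i\in B_{\theta r}(z)$. The function
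\[
\psi:=r^{-1}\big(\phi-\phi(z)-\Lambda d_i\big)-\kappa
\]
is negative on $B_{\theta r}(z_i)$ and at least $\kappa$ on $B_{\theta r}(y)$. Let $\beta$ be smooth and non-decreasing, with bounded derivative, vanishing exactly on $(-\infty,0]$. Let $\omega(s):=(3-s)_+^m$ with $m\ge3(2n+1)/\theta$.

We apply Lemma \ref{lem:laplace} to $\Xi=\beta(\psi)\,\omega(d_i/r)$. To make $\Xi$ a $C^1$ function of $c_i$, we multiply it by a cut-off which vanishes near $d_i=0$ and equals $1$ for $d_i\ge\theta r/2$. This has no effect in the limit, because $\beta(\psi)=0$ on $B_{\theta r}(z_i)$. Using $\langle X_i,D\phi\rangle\le|X_i||D\phi|$, we obtain
\[
\int\beta(\psi)\Big(-\frac{\sinh d_i}r\,\omega'-n\,\omega\cosh d_i\Big)d\mm_Z
\le\int\frac{\sinh d_i}r\,\beta'(\psi)\,\omega\,(g-\Lambda)\,d\mm_Z .
\]
Where $\beta(\psi)\omega\ne0$ we have $\theta r\le d_i\le3r$. There the bracket is at least $\omega$ for small $r$, by the choice of $m$. Since $\omega\ge1$ on $B_{\theta r}(y)$,
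\[
\beta(\kappa)\,\mm_Z(B_{\theta r}(y))\le C\int_{B_{4r}(z)}(g-\Lambda)_+\,d\mm_Z=o\big(\mm_Z(B_{4r}(z))\big)\qquad\text{as }r\to0 .
\]
This contradicts the doubling property.
\end{proof}

\begin{proposition}\label{prop:hilbert}
$Z$ is infinitesimally Hilbertian.
\end{proposition}

\begin{proof}
We use a Hopf--Lax approximation, as in \cite{AGS}. Let $f,h$ be Lipschitz functions with compact support in a ball $B$. Put
\[
f_{s,k}:=\min_{i\le k}\Big\{f(z_i)+\frac{\cosh d_i-1}s\Big\},
\]
and let $\Gamma^f_{s,k}(z):=s^{-1}\sinh d_i(z)$ for the least minimizing index $i$. Do the same for $h$. By locality and Lemma \ref{lem:parallelogram}, almost everywhere
\[
|\nabla(f_{s,k}+h_{s,k})|^2+|\nabla(f_{s,k}-h_{s,k})|^2\le2(\Gamma_{s,k}^f)^2+2(\Gamma^h_{s,k})^2 .
\]
As $k\to\infty$, the minimizing points stay bounded and accumulate at minimizers $y$ of $f+(\cosh\sfd(z,\cdot)-1)/s$. Moving $y$ towards $z$ along a geodesic shows that $s^{-1}\sinh\sfd(z,y)\le\lip f(y)$. Hence $\limsup_k\Gamma^f_{s,k}\le\operatorname{Lip}f$ and $\limsup_{s\to0}\limsup_k\Gamma^f_{s,k}\le\lip_af$. Also $f_{s,k}\to f$ uniformly on $B$ in the same iterated limit. Lower semicontinuity and Fatou's lemma give
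\[
\int\big(|\nabla(f+h)|^2+|\nabla(f-h)|^2\big)\,d\mm_Z\le2\int\big((\lip_af)^2+(\lip_ah)^2\big)\,d\mm_Z .
\]
By (F1), the energy satisfies the parallelogram inequality for all Sobolev functions. Applying it to $f+h$ and $f-h$ gives the reverse inequality.
\end{proof}

\subsection{A non-sharp curvature-dimension condition}

Optimal transport on the cone does not project to quadratic optimal transport on $Z$. However, the logarithmic cost is compatible with dilations, so it induces a cost on $Z$. We recover the quadratic cost by chaining many short steps.

\begin{proposition}\label{prop:nonsharp}
$Z$ is $\RCD(-N\kappa^2,N)$ for a universal constant $\kappa$.
\end{proposition}

\begin{proof}
\emph{Step 1: three costs.}
For $0<a<b$ and $r'>re^d$ define
\[
\mathsf K_{ab}(r,r',d):=b\log\frac{r'}b-a\log\frac ra-(b-a)\log\frac{\tau_d(r,r')}{b-a},
\qquad\sfk_{ab}(d):=\min_{r,r'}\mathsf K_{ab}.
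\]
In terms of $\varsigma=\log(r'/r)$, and up to an additive constant,
\[
\mathsf K_{ab}=\frac{a+b}2\,\varsigma-\frac{b-a}2\log\Big(\sinh\frac{\varsigma+d}2\,\sinh\frac{\varsigma-d}2\Big).
\]
This function has positive definite Hessian on $\{\varsigma>|d|\}$ and is coercive in $\varsigma$. So the minimizer $\varsigma_{ab}(d)$ is unique, smooth and even, with $\varsigma_{ab}(0)=\log(b/a)$. The cost $\sfk_{ab}$ is smooth and even, with $\sfk_{ab}(0)=0$ and $\sfk_{ab}''>0$. The reverse triangle inequality in $\R^{1,1}$ and the concavity of the logarithm give
\begin{equation}\label{eq:subadd}
\sfk_{36}(d'+d'')\le\sfk_{34}(d')+\sfk_{46}(d'').
\end{equation}

Suppose that $(r,z),(r',z'),(r'',z'')$ satisfy \eqref{eq:between} with $\lambda=\frac13$, and that $\log(r''/r)=\varsigma_{36}(d)$, where $d=\sfd(z,z'')$. Then $\mathsf K_{34}+\mathsf K_{46}=\mathsf K_{36}$ on this triple. So equality holds in \eqref{eq:subadd} for $d'=\sfd(z,z')$ and $d''=\sfd(z',z'')$. By \eqref{eq:collinear}, the ratios $r/r'$ and $r''/r'$ are smooth even functions of $d$, equal to $\frac34$ and $\frac32$ at $d=0$. Thus
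\begin{equation}\label{eq:ratios}
\frac{2r}{3r'}\ge\frac12e^{-\omega(d)},\qquad\frac{r''}{3r'}\ge\frac12e^{-\omega(d)},
\end{equation}
for a universal continuous function $\omega$ with $\omega(d)=O(d^2)$ as $d\to0$.

\emph{Step 2: a three-point inequality.}
Let $\bar\mu,\bar\mu''$ be probability measures on $Z$ with bounded support. We claim that there is a random triple $(z,z',z'')$, with marginals $\bar\mu,\bar\mu',\bar\mu''$, which minimizes $\mathbb E[\sfk_{34}(\sfd(z,z'))+\sfk_{46}(\sfd(z',z''))]$ given the outer marginals, and which satisfies
\begin{equation}\label{eq:three}
\cU(\bar\mu')\ge\tfrac12\,e^{-\mathbb E\,\omega(\sfd(z,z''))}\big(\cU(\bar\mu)+\cU(\bar\mu'')\big).
\end{equation}
By averaging over small cells and using compactness, we may assume that $\bar\mu,\bar\mu''$ have bounded densities.

Let $(z,z'')$ be a $\sfk_{36}$-optimal coupling, and let $s$ be independent of it and uniform in $[0,\Lambda]$. Let $\pi$ be the law of
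\[
\big((e^s,z),\ (e^{s+\varsigma_{36}(\sfd(z,z''))},z'')\big).
\]
Property (T) with $\lambda=\frac13$ gives a plan $\eta$ with $\int\mathsf K_{36}\,d\eta\le\int\mathsf K_{36}\,d\pi$. The right-hand side is the optimal $\sfk_{36}$-cost. Hence $\log(r''/r)=\varsigma_{36}(d)$ holds $\eta$-a.e., and the outer components of $\eta$ project to a $\sfk_{36}$-optimal coupling. By Step 1, the projection of $\eta$ to $Z^3$ is a minimizing triple.

Since $\mm_C=r^N\,d(\log r)\otimes\mm_Z$, the outer marginals of $\eta$ satisfy
\[
\cU(\mu_0)=\Lambda^{1/N}e^{\mathbb E\log r}\,\cU(\bar\mu),\qquad
\cU(\mu_1)\ge\Lambda^{1/N}e^{\mathbb E\log r''}\,\cU(\bar\mu'').
\]
Here we used $\mu_1\le\Lambda^{-1}d(\log r)\otimes\bar\mu''$. As $\log r'\in[0,\Lambda+C]$, Jensen's inequality gives
\[
\cU(\mu_{1/3})\le(\Lambda+C)^{1/N}e^{\mathbb E\log r'}\,\cU(\bar\mu').
\]
Insert these in (T), use \eqref{eq:ratios}, and let $\Lambda\to\infty$. The claim follows by compactness.

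\emph{Step 3: chains.}
Let $\bar\mu_0,\bar\mu_1$ have bounded support and finite entropy, and let $W>0$ be their Wasserstein distance. Consider random chains $(y_0,\dots,y_{2k})$ in $Z$ with these end marginals. Charge the odd steps with $\sfk_{34}$ and the even steps with $\sfk_{46}$. By strict convexity and Step 1, a cheapest chain between two points at distance $d$ lies on a geodesic, has $\sfd(y_{i-1},y_{i+1})=d/k$ for all $i$, and costs $k\,\sfk_{36}(d/k)$. Hence all random chains of least expected cost satisfy $\mathbb E\,\sfd(y_0,y_{2k})^2=W^2+o(1)$ as $k\to\infty$, uniformly.

Following an idea of Rajala \cite{Ra}, choose among these chains one that maximizes $\sum_i\cU_i$, where $\cU_i$ is the value of $\cU$ on the law of $y_i$. It exists by compactness and upper semicontinuity. Fix $0<i<2k$, and replace $(y_{i-1},y_i,y_{i+1})$ by the triple of Step 2, read backwards if $i$ is even. Gluing gives another chain of least cost, in which only the $i$-th marginal has changed. By maximality and \eqref{eq:three},
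\[
\cU_{i-1}+\cU_{i+1}\le2e^{CW^2/k^2}\cU_i\le2\cosh\Big(\frac{\kappa W}{2k}\Big)\cU_i
\]
for large $k$, with $C$ and $\kappa$ universal. The discrete maximum principle yields \eqref{eq:CDe} at $s=i/2k$. As $k\to\infty$, the marginals subconverge to a $W_2$-geodesic, which satisfies \eqref{eq:CDe} by upper semicontinuity.

Measures in $\mathcal P_2(Z)$ with unbounded support are handled by restriction to large balls. Indeed, $\mm_Z$ grows at most exponentially, so the entropy is lower semicontinuous along weakly convergent sequences with bounded second moments. Proposition \ref{prop:hilbert} and (F2) conclude the proof.
\end{proof}

\subsection{The sharp constants}

\begin{proof}[Proof of Theorem \ref{thm:RCD}]
We use the two-dimensional localization of \cite{CKS}. By Proposition \ref{prop:nonsharp}, (F3) applies. Let $\phi$ be $1$-Lipschitz, with needles $X_q$ and densities $h_q$, viewed as functions of $\phi$. The map
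\[
\Pi:C(Z)\to\R^{1,1},\qquad\Pi(r,z):=(r\cosh\phi(z),\,r\sinh\phi(z)),
\]
does not decrease time separations. It preserves a positive one exactly when $|\phi(z)-\phi(z')|=\sfd(z,z')$. It identifies the cone over $X_q$ with a wedge of $\R^{1,1}$, on which the conditional measure of $\mm_C$ is $W_q^{n-1}\mathcal L^2$, where $W_q:=r\,h_q^{1/(n-1)}$.

Fix $P_0\ll P_1$ in the future cone of the origin and $\lambda\in(0,1)$, and put $P_\lambda:=(1-\lambda)P_0+\lambda P_1$. Let $\mathcal Q$ be a set of needles of finite positive measure whose wedges contain a fixed compact neighbourhood of the segment $[P_0,P_1]$. Assume that over this neighbourhood the $|\log W_q|$ are uniformly bounded and the needles stay in a bounded set. Let $\bar W_s$ be the geometric mean of $W_q(P_s)$ over $\mathcal Q$, for $s\in\{0,\lambda,1\}$, and put $\rho_s:=(1-s)\bar W_0+s\bar W_1$. Let $\Delta_s$ be the Euclidean disc with centre $P_s$ and radius $\ve\rho_s$, and let $\mu_s$ be the measure $\mathcal L^2\llcorner_{\Delta_s}\otimes\,dq\llcorner_{\mathcal Q}$, normalized. Let $\pi$ be the coupling of $\mu_0,\mu_1$ given in each wedge by the map $P\mapsto P_1+\frac{\rho_1}{\rho_0}(P-P_0)$.

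For small $\ve$, all pairs in $\Delta_0\times\Delta_1$ are timelike related. In null coordinates,
\[
2\log\tau(x,y)=\log(y^+-x^+)+\log(y^--x^-).
\]
The map above is increasing in each null coordinate separately. By one-dimensional monotone rearrangement, it induces the unique maximizer of $\int\log\tau$ between the uniform measures on $\Delta_0$ and $\Delta_1$. So the plan $\eta$ given by (T) projects to this maximizer, and $\Pi$ preserves $\tau_C(x,x'')$ for $\eta$-a.e.\ triple. By (F3) and \eqref{eq:collinear}, almost every triple lies in a single wedge, and the middle marginal of $\eta$ is $\mu_\lambda$.

As $\ve\to0$, the entropy inequality becomes
\[
\big(\rho_\lambda^2\bar W_\lambda^{n-1}\big)^{1/N}\ge(1-\lambda)\big(\rho_0^2\bar W_0^{n-1}\big)^{1/N}+\lambda\big(\rho_1^2\bar W_1^{n-1}\big)^{1/N}=\rho_\lambda .
\]
That is, $\bar W_\lambda\ge(1-\lambda)\bar W_0+\lambda\bar W_1$. Since $\mathcal Q$ is arbitrary, the same inequality holds for almost every $W_q$ whose open wedge contains the segment. Using countably many $(P_0,P_1,\lambda)$ and continuity, almost every $W_q$ is concave along timelike segments.

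Any two points $P,P'$ of the open wedge can be written as $(1-\lambda)P_0$ and $\lambda P_1$ with $P_0\ll P_1$, by taking $\lambda$ small. As $W_q$ is $1$-homogeneous, $W_q(P+P')\ge W_q(P)+W_q(P')$. In terms of $k_q:=h_q^{1/(n-1)}$ this reads
\[
k_q(\phi+sd)\ge\frac{\sinh((1-s)d)}{\sinh d}\,k_q(\phi)+\frac{\sinh(sd)}{\sinh d}\,k_q(\phi+d),\qquad s\in[0,1].
\]
So $h_q$ is a $\CD(-(n-1),n)$ density. By (F3) and Proposition \ref{prop:hilbert}, $Z$ is $\RCD(-(n-1),n)$.
\end{proof}

\section{Conical structure in terms of asymptotic expansion}

Both main theorems follow from the next statement.

\begin{theorem}\label{thm:sequence}
Let $(M_j,g_j,V_j)$ satisfy \eqref{eq:standing}, and let $\ve\in(0,1)$. Then the events of $S_1$ which are not $\ve$-conical fill a vanishing fraction of its volume.
\end{theorem}

\begin{proof}
Otherwise, along a subsequence, the sets $B_j$ of such events satisfy the hypothesis of Lemma \ref{lem:local}. Take $x^0_j\in B_j$, $Z$, $G_j$ and $\Psi_j$ from Proposition \ref{prop:limit}. By Theorem \ref{thm:RCD}, $Z$ is $\RCD(-(n-1),n)$. Restrict $\Psi_j$ to the points of $G_j$ with $t<t(x_j^0)/\ve$ and $r\circ\Psi_j<r_0/\ve$, and compose it with the dilation $r\mapsto r/r_0$.

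For large $j$, Proposition \ref{prop:limit} gives (i), (ii) and the Prokhorov bound of Definition \ref{def:conical}. The Hausdorff bound follows from weak convergence, because $F_Z$ is open and relatively compact and $\mm_C$ has full support. Hence $x_j^0$ is $\ve$-conical, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:quant}]
Suppose that Theorem \ref{thm:quant} fails along a sequence $\delta_j\to0$. Rescale the metrics so that $T=1$, and divide all measures by $A(1)$. By monotonicity, \eqref{eq:pinch} implies \eqref{eq:standing}. This contradicts Theorem \ref{thm:sequence}.

If $\Theta>0$ and $R_j\to\infty$, then by \eqref{eq:limits} the spacetimes $(M,R_j^{-2}g,V)$ satisfy \eqref{eq:standing}, with measures divided by $N\Theta$. Theorem \ref{thm:sequence} gives Theorem \ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:CMC}
Suppose that $J^+(V)$ contains smooth spacelike Cauchy hypersurfaces $\Sigma_k$ of constant mean curvature $H_k\downarrow0$, with $\liminf_kH_k^n\operatorname{Area}(\Sigma_k)>0$. Then the conclusion of Theorem \ref{thm:main} holds.
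\end{corollary}

\begin{proof}
Lemma \ref{lem:area} gives $\operatorname{Area}(\Sigma_k)\le A^*(n/H_k)$. So $\Theta>0$, by \eqref{eq:limits}.
\end{proof}

\subsection{Sharpness of Theorem \ref{thm:main}}

The following construction is modelled on the Riemannian examples of Colding and Naber \cite{CN}.

\begin{proposition}\label{prop:examples}
Let $(g_s)_{s\ge0}$ be a smooth family of metrics on a closed connected $n$-manifold $\Sigma$, all with the same volume form and with $\Ric_{g_s}\ge-(n-1)g_s$. There are functions $a(r)\sim r$ and $s(r)\uparrow\infty$ such that
\[
g=-dr^2+a(r)^2g_{s(r)}\qquad\text{on }(r_1,\infty)\times\Sigma
\]
satisfies \eqref{eq:SEC} and $\Theta>0$. For each $R>1$, on $\{1/R\le r/T\le R\}$ the slice metrics of $T^{-2}g$ are $(1+o(1))$-bi-Lipschitz to those of the cone over $(\Sigma,g_{s(T)})$, as $T\to\infty$.
\end{proposition}

\begin{proof}
Put $\xi:=\log r$ and choose $a$ with $a'=1+\xi^{-1/4}$. Since $\xi^{-3/4}$ is not integrable, we can let $s\to\infty$ so slowly that $\partial_\xi g_s$, $\nabla\partial_\xi g_s$ and $\partial^2_\xi g_s$ are $o(\xi^{-3/4})$ in the $g_s$-norm. The shape operator of the slices is $(a'/a)\Id$ plus a trace-free term of size $o(\xi^{-3/4})/r$. In an orthonormal frame, the Riccati, Codazzi and Gauss equations give
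\begin{gather*}
r^2\Ric_{00}=\big(\tfrac n4+o(1)\big)\xi^{-5/4},\qquad r^2\Ric_{0i}=o(\xi^{-3/4}),\\
r^2(\Ric_{il})\ge\big(2(n-1)+o(1)\big)\xi^{-1/4}\,\Id .
\end{gather*}
So $\Ric_g$ is positive definite if $r_1$ is large. The slices are compact Cauchy hypersurfaces. If $V$ is one of them, then $\tau_V-r$ is constant and $N\Theta=\vol_{g_0}(\Sigma)>0$. The last assertion holds because $a/r\to1$ and $\partial_\xi g_s\to0$.
\end{proof}

Thus the cone over any pointed measured Gromov--Hausdorff limit of $(\Sigma,g_{s_k})$, with $s_k\to\infty$, is a blow-down of this spacetime. A constant hyperbolic family shows that the constants in $\RCD(-(n-1),n)$ cannot be improved. A non-constant loop of flat tori of unit volume gives non-unique blow-downs. Degenerating flat tori give non-compact cross-sections of lower dimension. For $n=2$, convex surfaces of fixed area converging to the boundary of a cube give a singular cross-section.

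\end{document}
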